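\documentclass[11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amsthm,amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}
\newcommand{\Oh}{\mathcal O}\newcommand{\Mh}{\mathcal M}\newcommand{\Hh}{\mathcal H}
\newcommand{\Dh}{\mathcal D}\newcommand{\Gh}{\mathcal G}\newcommand{\Eh}{\mathcal E}
\newcommand{\of}{\mathfrak o}\newcommand{\lf}{\mathfrak l}\newcommand{\ff}{\mathfrak f}
\newcommand{\bz}{\mathbf z}\newcommand{\be}{\mathbf e}\newcommand{\bn}{\mathbf n}
\newcommand{\Sha}{\operatorname{Sha}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Sym}{\operatorname{Sym}}\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\GL}{\operatorname{GL}}\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Norm}{\operatorname{N}}
\newtheorem{lemma}{Lemma}[subsection]
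\newtheorem{prop}[lemma]{Proposition}\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}\newtheorem{cor}[lemma]{Corollary}
\begin{document}

\begin{center}{\bf\Large Finiteness of Tate--Shafarevich groups in the Tamagawa number conjecture for CM elliptic curves and their powers}\\[4mm]
{\large }\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Introduction}
We show that the Tate--Shafarevich groups in the Tamagawa number conjecture for a CM elliptic curve, and for all its powers, are finite throughout the non-critical range. This removes the finiteness hypothesis from the theorem of Kings \cite{Ki1} and turns that theorem into a class number formula.

Kings proved an equality of determinants which relates Deninger's K-theory element to \'etale cohomology. It gives the conjectured index formula once a group $H^2_p$ is known to be finite. This finiteness, expected by Jannsen \cite{Ja}, was proved for regular $p$ by Soul\'e and Wingberg \cite{So2,Win}. For fixed $p$, Soul\'e \cite{So1} proved it for all twists outside an unspecified finite set. Bars \cite{Ba1,Ba2} extended these results to Hecke characters.

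All of this concerns one prime at a time. The formula of Bloch and Kato \cite{BK} contains the order of a single group, a product over all $p$. For critical twists of newforms, Kato \cite[14.2]{Ka} deduced the finiteness of this product from the non-vanishing of an L-value. At a non-critical twist the Euler system only gives a bound by the index of a K-theory class, and the K-group is not known to be finitely generated.

We prove that the product is finite for every newform and every twist to the right of the critical strip. The range includes the first trivial zero in every weight. This case is needed for $K_2(E)$ and for the motives $h^m(E^d)(m+1)$ with $1\le m\le d$.

The proof studies cup products of Heegner classes with elliptic units. We view them as symbols attached to CM points on a product of two modular curves. Their generating series is a version of Kudla's series \cite{Ku} with values in Galois cohomology. An integral Sturm bound shows that the symbols generate a finitely generated group, uniformly in $p$. The theory of Siegel modular forms then shows that the symbols we need are torsion. Finally, a derivative construction shows that a large Tate--Shafarevich group would produce a symbol of large order.

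Several ideas are borrowed. The plan of bounding $H^2$ by relations among symbols goes back to Bass and Tate \cite{BT}, and the link between cup products of units and modular forms is due to Sharifi \cite{Sh}. The passage from divisors to zero cycles through Fourier--Jacobi series follows W.~Zhang \cite{Zh}, Raum \cite{Ra} and Bruinier--Raum \cite{BR}. The non-vanishing argument combines Sinnott's trace trick \cite{Si} with the method of Vatsal \cite{Va} and Cornut \cite{Co}. The derivative is a variant of Kolyvagin's.

The full conjecture remains open. We do not prove that Deninger's element spans the K-group. At the primes excluded in \cite{Ki1} we prove finiteness but do not compute the index.

The first section states the results. The second defines the symbols, and the third studies their generating series. The fourth treats Heegner classes and elliptic units, and the last contains the proof of the main theorem.

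\section{The Bloch--Kato conjecture for CM elliptic curves}
Here we formulate the main theorem, its consequence for L-values, and the result on newforms from which both follow.

\subsection{The main theorem}
Let $X$ be smooth and proper over a number field $F$. Let $S$ be a finite set of primes containing those over $p$ and those of bad reduction. Put
\[
T_p:=H^m(X_{\bar F},\Z_p(r)),\qquad H^i_p:=H^i(\Oh_S,T_p).
\]
The conjecture is stated in \cite[1.1.1]{Ki1} for $m-2r\le-3$ and $r>\inf(m,\dim X)$.

\begin{defn} For a $p$-adic lattice $T$ with Galois action unramified outside $S$ let
\[
\Sha(F,T):=\ker\Big(H^2(\Oh_S,T)\to\bigoplus_{v\in S}H^2(F_v,T)\Big).
\]
\end{defn}
If $T$ is pure of weight $\ne-2$, the localization sequence shows that $H^2(\Oh_S,T)$ injects into $H^2(\Oh_{S'},T)$ for $S'\supset S$, and that $\Sha(F,T)$ does not depend on $S$.

\begin{thm}\label{main}
Let $K$ be an imaginary quadratic field and $F/K$ a finite extension. Let $E/F$ be an elliptic curve with CM by an order of $K$ such that $F(E_{\rm tors})/K$ is abelian. Let $X=E^d$, $m-2r\le-3$ and $r>\inf(m,d)$. Then:\\
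a) For every prime $p$ the group $H^2_p$ is finite, and $H^1_p$ has the predicted rank $[F:K]\binom{2d}{m}$.\\
b) The group $\prod_p\Sha(F,T_p)$ is finite.
\end{thm}

\noindent{\bf Remark:} i) The hypothesis on $E$ always holds if $F=K$.\\
ii) In this range the local conditions of Bloch--Kato for $T_p^*(1)\otimes\Q_p$ are zero. By Poitou--Tate duality and \cite{Fl}, the group in b) is therefore their Tate--Shafarevich group of $h^m(X)(r)$.\\
iii) For $m=1$, $r=2$ the group $H^2_p$ receives a local contribution at every anomalous prime. This is why b) is stated for $\Sha$.

\subsection{The formula for the L-value}
Now let $F=K$, let $X=E$ have CM by $\Oh_K$, and take $m=1$, $r=k+2$ with $k\ge0$. Let $\psi$ be the CM character, $\ff$ its conductor, $S$ the set of primes dividing $p\ff$, and $\Oh_p=\Oh_K\otimes\Z_p$. Let $\eta$ generate $H^1(E(\C),\Z(k+1))$ over $\Oh_K$. Deninger \cite{Den} constructs $\xi_0\in H^2_{\Mh}(E,k+2)$ with Deligne regulator
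\[
r_{\Dh}(\xi_0)=L^*(\bar\psi,-k)\,\eta .
\]
The element $\xi$ of \cite[1.2.2]{Ki1} is $\Eh_p\xi_0$, where $\Eh_p=\prod_{v|p}(1-\bar\psi(v)\Norm v^k)$. Write $r_p$ for the $p$-adic regulator and put $B=6\Norm\ff$.

\begin{thm}[{\cite[1.1.5]{Ki1}}]\label{kings}
If $p\nmid B$ and $H^2_p$ is finite, then $r_p(\Eh_p\xi_0)$ is a basis of $\det_{\Oh_p}R\Gamma(\Oh_S,T_p)^{-1}\subset H^1_p\otimes\Q_p$.
\end{thm}

\begin{cor}\label{formula} For every $k\ge0$:\\
a) The weak Tamagawa number conjecture \cite[1.1.2]{Ki1} holds for all $p\nmid B$.\\
b) For almost all $p$, split or inert, $r_p(\xi_0)$ is an $\Oh_p$-basis of $H^1_p$.\\
c) The elements of $K\xi_0$ whose $p$-adic regulator is integral for all $p\nmid B$ form a free $\Oh_K[1/B]$-module of rank one. If $R$ is the covolume of its image under $r_{\Dh}$, then
\[
L^*(E/K,-k)=R\cdot\prod_{p\nmid B}\frac{\#H^2_p\cdot|\Norm_{K/\Q}\Eh_p|_p}{\#(H^1_p)_{\rm tors}}
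\]
up to a unit of $\Z[1/B]$, and almost all factors equal $1$.
\end{cor}

\subsection{The theorem for newforms}
Let $V_\lambda(f)$ be the cohomological $\lambda$-adic representation of a newform $f$.

\begin{thm}\label{newform}
Let $f$ be a newform of weight $a+2\ge2$, of any level and character, with or without CM. Let $r\ge a+2$ and let $W\subset V_\lambda(f)(r)$ be a stable lattice. Then $\Sha(\Q,W)$ is finite for every $\lambda$ and zero for almost all $\lambda$.
\end{thm}

\section{Symbols at CM points}
In this section we choose a cuspidal class and an Eisenstein class on a modular curve and evaluate their product at pairs of CM points.

\subsection{Notations and conventions}
Write $r=a+k+2$ and $b=a+2k$. Choose $q\in\{7,11,19\}$ such that $f$ has no CM by $M=\Q(\sqrt{-q})$. Choose a finite set of primes $\Sigma$ containing $q$ and the divisors of the level. Let $L\subset\C$ be a sufficiently large number field containing $\mu_q$ and the coefficients of $f$. For $\lambda|p$ let $\Oh$ be the ring of integers of $L_\lambda$ and $\Oh_n=\Oh/p^n$.

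Let $T\subset V_\lambda(f)(1)$ be the lattice coming from the integral cohomology of the modular curve, and put $W=T(a+k+1)$. It suffices to treat this lattice, because $V_\lambda(f)$ is residually irreducible for almost all $\lambda$ \cite{Ri2}.

We call $p$ {\em large} if it lies outside a finite set which depends only on the choices made in this section. In sections 4 and 5 we assume that $p$ is large or lies in $\Sigma\smallsetminus\{q\}$. This is enough, as $q$ and $\Sigma$ can be chosen to accommodate any given $p$.

A {\em constant} is a non-zero element of $\Oh$ which is independent of $n$ and of the auxiliary primes chosen in terms of $n$, and which is a unit if $p$ is large. We write $x\approx0$ if $x$ is killed by a constant.

The ring of integers $\of$ of $M$ has class number one and units $\pm1$. Let $\A$ be the finite adeles of $\Q$. Fix a $\hat\Z$-basis of $\hat\of$ which is $(\sqrt{-q},1)$ at $q$. Then
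\[
\GL_2(\hat\Z)\supset\hat\of^\times=\Delta\times\Gamma,\qquad
\Delta=\Z_q^\times\times\prod_{\ell\neq q}\of_\ell^\times,\qquad\Gamma=\exp(\sqrt{-q}\,\Z_q).
\]
In $\SL_2(\Q_q)$ put $\bn(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $d_s=\operatorname{diag}(q^s,q^{-s})$.

Let $Y=Y(N)$ be the modular curve of full level $N$ over $\Z[1/Np]$. Let $\Hh$ be the relative Tate module. Its symmetric tensors $\Hh^{[j]}$ are dual to the polynomials of degree $j$ on $\Hh$. For $\ell\nmid N$ the Hecke operator is $(T_\ell\bz)(A)=\sum\varphi_*\bz(A')$, summed over the $\ell$-isogenies $\varphi:A'\to A$. Compact supports are taken relative to the base.

\subsection{The two classes}
\begin{prop}\label{classes}
There are an integer $N$ whose prime divisors form $\Sigma$, a character $\nu_0$ of $\Delta$ modulo $N$, and for all $\lambda$ classes
\[
\bz\in H^1_c(Y,\Hh^{[a]}\otimes T),\qquad\be\in H^1(Y,\Hh^{[b]}\otimes\Oh(1)),
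\]
whose images in $H^1$ have the following properties.\\
i) $\Delta$ acts on $\bz$ by $\nu_0^{-1}$ and on $\be$ by $\nu_0$. The character $\nu_0$ is non-trivial on $\of_w^\times$ for every $w|N$, $w\nmid q$.\\
ii) Both classes are fixed by $\bn(\Z_q)$ and $\operatorname{diag}(\Z_q^\times,1)$, and are killed by $\sum_{j\bmod q}\bn(j/q)$.\\
iii) $T_\ell\bz=t_\ell\bz$ and $T_\ell\be=t'_\ell\be$, where $|t_\ell|=|a_\ell(f)|$ and $t'_\ell\neq0$. If $\ell\equiv1\bmod N$, then $t_\ell=a_\ell(f)$ and $t'_\ell=1+\ell^{b+1}$.\\
iv) Their restrictions to $Y_{\bar\Q}$ are not torsion, and are non-zero modulo $p$ if $p$ is large.
\end{prop}
\begin{proof}
As $H^0_c(Y_{\bar\Q},\cdot)=0$, a class $\bz$ is the same as a Galois invariant geometric class. Rationally, and in the limit over $N$, these form an irreducible cuspidal representation $\bigotimes\pi_\ell$ of $\GL_2(\A)$. Betti cohomology gives a model of it over $L$ which is independent of $\lambda$.

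Outside $\Sigma$ take the spherical vector. At $q$ take the characteristic function of $\Z_q^\times$ in the Kirillov model. At the other $\ell\in\Sigma$ no open subgroup of $\of_\ell^\times$ acts trivially on $\pi_\ell$, since its normal closure contains $\SL_2(\Q_\ell)$. So we can take an eigenvector for a character of large conductor. Its restriction to $\Z_\ell^\times$ is fixed, hence it is ramified at all $w|\ell$. This defines $\bz$ and $\nu_0$, with $\nu_0(-1)=(-1)^a=(-1)^b$.

For $\be$ we use the Eisenstein symbol \cite[\S7]{LSZ}. This is an equivariant map from Schwartz functions on $\A^2$ (vanishing at $0$ if $b=0$) to $\varinjlim H^1(Y,\Hh^{[b]}(1))\otimes\Q_p$. On the part with central character $\nu_0$, its residue at the cusps is a product of local surjections onto principal series $I_\ell$. The orbit of $\of_\ell^\times$ on $\mathbb P^1(\Q_\ell)$ through $1\in\of_\ell$ is open with stabilizer $\Z_\ell^\times$. So $I_\ell$ contains the required character of $\of_\ell^\times$. The generic constituent of $I_q$ contains a vector as in ii).

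Conditions i) and ii) are cut out by idempotents. Hence some Schwartz function satisfies them, is spherical outside $\Sigma$, and has non-zero residue. It vanishes at $0$ by ii). The residues are algebraic numbers independent of $\lambda$.

By \cite[4.2.9]{Ki1} and \cite{Ki2}, for $c\equiv1\bmod N$ prime to $6p$, the Eisenstein class of an $N$-torsion section $t$ equals
\begin{equation}\label{soule}
\Big(\sum_{p^nt_n=t}{}_c\vartheta(t_n)\otimes(Nt_n)^{\otimes b}\Big)_n
\end{equation}
up to the factor $c^2-c^{-b}$ and a fixed rational number. Here ${}_c\vartheta$ is Kato's theta function. So $\be$ is integral for almost all $p$. The torsion of the groups $H^1$ above is a quotient of an $H^0$ with divisible coefficients; it is finite, and zero for almost all $\lambda$. After multiplying both classes by one integer, they are integral for all $\lambda$ and i)--iii) hold exactly.
\end{proof}

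\subsection{The symbols}
Let $Y_2(N)\subset Y\times Y$ be the part where the Weil pairings of the two level structures agree. It is a scheme over $\Z[\mu_N,1/Np]$. Let $y=(A,A')$ be a closed point of its generic fibre. As $N\ge3$, all isogenies $\varphi:A\to A'$ are defined over $\Q(y)$. Each has a matrix $\bar\varphi\in M_2(\Z/N)$ with $\det\bar\varphi\equiv\deg\varphi$.

For independent $\varphi_1,\varphi_2$ and $0\le i\le a$, consider the polynomial on $T_pA\times T_pA'$
\[
P_i(\varphi_1,\varphi_2)(v,v')=\langle\varphi_1v,v'\rangle^{a-i}\langle\varphi_2v,v'\rangle^{i}\langle\hat\varphi_1v',\hat\varphi_2v'\rangle^k .
\]
Here $\langle\,,\rangle$ is the Weil pairing and $\hat\varphi$ the dual isogeny. The polynomial has bidegree $(a,b)$ and values in $\Z_p(a+k)$. Under a change of $(\varphi_1,\varphi_2)$ the $P_i$ transform by $\det^k\otimes\Sym^a$. CM points are integral, so we can define
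\[
s_i(y,\varphi_1,\varphi_2):=\Cor_{\Q(y)/\Q(\mu_N)}\big\langle P_i(\varphi_1,\varphi_2),y^*(\bz\boxtimes\be)\big\rangle\in H^2(\Z[\mu_N,1/Np],W).
\]

\begin{defn}
Let $Q=(m,\rho,n)$ be a positive definite integral binary form and let $\mu=(\mu_1,\mu_2)\in M_2(\Z/N)^2$. Put $c_i(Q,\mu)=\sum s_i(y,\varphi_1,\varphi_2)$, summed over all triples with $\deg(x_1\varphi_1+x_2\varphi_2)=Q(x_1,x_2)$ and $\bar\varphi_j=\mu_j$. Let $c_i^0(Q,\mu)$ be the part of the sum where $\varphi_1,\varphi_2$ is a basis of $\Hom(A,A')$. Let
\[
\Mh\subset\prod_\lambda H^2(\Z[\mu_N,1/Np],W)
\]
be the $\Oh_L$-module generated by all $c_i(Q,\mu)$.
\end{defn}
Sort the terms of $c_i$ by the overlattice $\Hom(A,A')$ of $\Z\varphi_1+\Z\varphi_2$. Induction on $D(Q)=4mn-\rho^2$ then shows that $c^0_i(Q,\mu)\in\Mh$.

\begin{lemma}\label{primitive}
If $\End A=\End A'$ and $\varphi_1,\varphi_2$ is a basis of $\Hom(A,A')$, then $s_i(y,\varphi_1,\varphi_2)=c^0_i(Q,\mu)$.
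\end{lemma}
\begin{proof}
The form $Q$ is primitive. For any triple contributing to $c_i^0(Q,\mu)$, the element $\hat\varphi_1\varphi_2$ therefore generates $\End A$, an order of discriminant $-D(Q)$. Its action on $A[N]$ is determined by $\mu$. By the main theorem of complex multiplication, this determines $A$ with its level structure up to Galois conjugacy.

The $\End A$-module $\Hom(A,A')$ is determined by $Q$, and $A'=\Hom(A,A')\otimes_{\End A}A$. Some combination of $\mu_1,\mu_2$ is invertible and fixes the level structure of $A'$. So the sum has one term.
\end{proof}

\section{The generating series of the symbols}
This section uses only property iii) of \ref{classes} for $\ell\equiv1\bmod N$. Hence it also applies to the translates of $\be$ under $\GL_2(\Z/N)$. The results are theorems \ref{fg} and \ref{torsion}.

\subsection{Relations from Hecke correspondences}
Fix $m\ge1$, a matrix $\mu_1$ with $\det\mu_1\equiv m$, an index $i$ and a prime $\ell\nmid Nm$. Put $j=i+k$, $N'=N\ell^2$ and $\Dh=M_2(\Z/N')$. The form $\det/N'$ defines the Weil representation of $\SL_2(\Z/N')$ on functions on $\Dh$. It is defined over $\Z[\mu_{N'},1/N']$.

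For such a function $\eta$, let $Z(n,\eta)$ be the following cycle on $Y_2(N')$. It is the curve of pairs $(y,\varphi)$ with $\deg\varphi=n$, weighted by $\eta(\bar\varphi)$ and equipped with the coefficient $\langle\varphi v,v'\rangle^j$. Write $[Z(n,\eta)]$ for its rational Betti class and $e(x)=\exp(2\pi\sqrt{-1}\,x)$.

\begin{thm}[\cite{KM}, {\cite[1.1]{FM}}]\label{fm}
The series $\sum_{n>0}[Z(n,\eta)]e(n\tau/N')$ are the components of a holomorphic modular form of weight $j+2$ for the Weil representation.
\end{thm}
This is the case of signature $(2,2)$ and genus one. The constant term for $j=0$ is the class of the Hodge bundle, which vanishes on the open surface.

Lift $\mu_1$ to $\mu_1'\in\Dh$ with $\det\mu'_1\equiv m$, and put $\Dh_1=\ell\Dh+\Z\mu_1'$. The orthogonal $\Dh_1^\perp$ is isotropic. So the space $\Xi$ of functions supported on $\Dh_1$ and invariant under $\Dh_1^\perp$ is a subrepresentation.

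If $\varphi_1$ has matrix $\mu'_1$, the isogenies with matrix in $\Dh_1$ are the $\ell\varphi_2+\alpha\varphi_1$ with $0\le\alpha<\ell$. The class in $\Dh_1/\Dh_1^\perp$ is equivalent to the data
\begin{equation}\label{coord}
\alpha,\qquad\varphi_2\bmod N,\qquad(\varphi_1,\varphi_2)\bmod\ell,
\end{equation}
where $(\,,)$ is the bilinear form of $\deg$. These data make sense at level $N$. For $\eta\in\Xi$ we put
\[
B(n,\eta)=\sum\eta(\ell\varphi_2+\alpha\varphi_1)\,s_i(y,\varphi_1,\ell\varphi_2+\alpha\varphi_1).
\]
The sum is over $0\le\alpha<\ell$ and the triples of level $N$ with $\deg\varphi_1=m$, $\bar\varphi_1=\mu_1$ and $\deg(\ell\varphi_2+\alpha\varphi_1)=n$. It is a combination of coefficients $c_{i'}(Q,\mu)$ with
\begin{equation}\label{discbound}
\ell^2D(Q)\le4mn .
\end{equation}

\begin{prop}\label{relations}
Put $N_1=N\cdot(a+k+3)!$. Let $R\subset\C$ be a ring in which $N_1\ell(\ell^2-1)$ is invertible. Then every $R$-linear relation among the $[Z(n,\eta)]$, for $R$-valued $\eta\in\Xi$, holds among the $B(n,\eta)$ in $\Mh\otimes_\Z R$.
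\end{prop}
\begin{proof}
By flatness it suffices to treat a $\Z$-linear combination $Z$ with $[Z]=0$. We may multiply $Z$ by integers invertible in $R$, provided they do not depend on $\lambda$. We may also invert further primes in the base, as this is injective on $H^2(\cdot,W)$.

We claim that the absolute \'etale class of $Z$ then vanishes. If $j=0$, the closure of $Z$ induces zero on the Jacobian of $X(N')$. By the see-saw principle it is linearly equivalent to a sum of fibres over cusps. So $Z$ is principal on $Y_2(N')$.

If $j>0$, the geometric $H^0$ of the coefficient sheaf on $Y(N')$ is zero. By the K\"unneth formula, the geometric $H^1$ of $Y_2(N')$ and the torsion of its geometric $H^2$ are killed by the order of $H^0(\Gamma(N'),\Sym^j\Z^2\otimes\Q/\Z)$. This order involves only primes dividing $N'j!$. The claim follows from the Leray spectral sequence.

Let $C$ be the curve of pairs $(y,\varphi_1)$ of level $N'$ with $\deg\varphi_1=m$ and $\bar\varphi_1=\mu'_1$. Pull the class of $Z$ back to $C$. The components with $\varphi\in\Q\varphi_1$ contribute the class of the normal bundle. This is the tangent bundle of an open modular curve, which is killed by $6$. The other intersections are transverse, because a non-trivial elliptic transformation has derivative $\neq1$ at its fixed point.

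On $C$ apply the following map of coefficient sheaves: differentiate $k$ times with respect to $v$ in the direction $\hat\varphi_1v'$, then multiply by $\langle\varphi_1v,v'\rangle^{a-i}$. It sends $\langle\varphi v,v'\rangle^j$ to $\frac{j!}{i!}P_i(\varphi_1,\varphi)$. Now take the cup product with $\bz\cup\be$, which has compact support on $C$, and the trace to $\Q(\mu_N)$. The class of $Z(n,\eta)$ goes to
\[
\frac{j!}{i!}\,\#\GL_2(\Z/\ell^2)\,B(n,\eta),
\]
where the middle factor is the degree of $C$ over the same curve at level $N$. The factor in front of $B(n,\eta)$ is invertible in $R$.
\end{proof}

\subsection{Finite generation}
\begin{thm}\label{fg}
The module $\Mh[1/N_1]$ is generated by the finitely many $c_i(Q,\mu)$ with $Q$ reduced and $D(Q)\le N^2r^2/27$.
\end{thm}
\begin{proof}
It suffices to prove this after localizing at a prime $p_0\nmid N_1$. Let $Q=(m,\rho,n)$ be reduced with $D(Q)>N^2r^2/27$. Choose $\ell>4\sqrt{mn}$ prime to $Nmp_0$ with $\ell\not\equiv\pm1\bmod p_0$. Let $R=\Z_{(p_0)}[\mu_{N'}]$, a principal ideal domain.

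The $R$-module $H$ generated by the $[Z(n',\eta)]$, $\eta\in\Xi$, is free of finite rank. We claim that those with $n'/N'\le(j+2)/12$ generate it. Otherwise there are a maximal ideal $\mathfrak m$ and a linear form $H\to R$ which is non-zero modulo $\mathfrak m$ but kills these classes modulo $\mathfrak m$. By \ref{fm} we get a family of modular forms $g_\eta$ over $R$, stable under $\SL_2(\Z)$. Each vanishes modulo $\mathfrak m$ to order $>(j+2)/12$.

The product of the $\SL_2(\Z/N')$-translates of $g_\eta$ has level one. Modulo $\mathfrak m$ its order exceeds a twelfth of its weight, so it is zero. Hence one translate is zero modulo $\mathfrak m$. As $p_0\nmid N'$, the $q$-expansion principle gives $g_\eta\equiv0$. This holds for all $\eta$, a contradiction.

Let $\eta$ be the characteristic function of $(0,\mu_2,\rho)$ in the coordinates (\ref{coord}). Then $B(\ell^2n,\eta)=\ell^jc_i(Q,\mu)$. By \ref{relations} and (\ref{discbound}) this is an $R$-linear combination of coefficients for forms $Q'$ with
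\[
D(Q')\le\frac{mN(j+2)}3\le\frac{Nr}{3}\sqrt{\frac{D(Q)}3}<D(Q).
\]
As $R$ is faithfully flat over $\Z_{(p_0)}$, we conclude by induction.
\end{proof}

\subsection{Modularity}
Fix an $\Oh_L$-linear map $\Mh\to\C$ and denote images under it by the same letters. Define the formal series
\[
\Phi_\mu=\sum_{Q=(m,\rho,n)}\sum_{i=0}^a\binom ai c_i(Q,\mu)X_1^{a-i}X_2^i\;e\Big(\frac{m\tau'+\rho z+n\tau}N\Big).
\]
We use Raum's theorem \cite{Ra}. It says that a formal series of Jacobi forms of weight $\det^\kappa\otimes\Sym^a$, for a representation of $\operatorname{Sp}_4(\Z)$ with finite image, converges to a Siegel modular form if its coefficients obey the symmetry which exchanges $\tau$ and $\tau'$.

\begin{prop}\label{siegel}
$(\Phi_\mu)_\mu$ is a Siegel cusp form of weight $\det^{k+2}\otimes\Sym^a$ for the genus two Weil representation of $M_2(\Z/N)$.
\end{prop}
\begin{proof}
The transformation laws under translations and under $\GL_2(\Z)$ hold by definition, and only positive definite $Q$ occur. So we have to show that the coefficient $\phi(\tau,z)$ of $e(m\tau'/N)$ converges and transforms correctly under $\SL_2(\Z)$. Fix $\mu_1$.

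Apply to $\phi$ the Heisenberg translation by $(\alpha/\ell,\beta/\ell)$, with $\alpha,\beta\in\Z$, and put $z=0$. This replaces $\varphi_2$ by $\varphi_2+\frac\alpha\ell\varphi_1$ and inserts a phase. The coefficient of $\binom aiX_1^{a-i}X_2^i$ becomes
\begin{equation}\label{special}
\ell^{-j}\sum_nB(n,h_{\alpha,\beta}\eta_{\mu_2})\,e(n\tau/N').
\end{equation}
Here $\eta_{\mu_2}$ is the characteristic function of $\ell\mu_2+N\ell\Dh$, and
\[
(h_{\alpha,\beta}\eta)(x)=e\Big(\frac{\beta(\mu_1',x)-\alpha\beta m}{N'}\Big)\eta(x-\alpha\mu'_1).
\]
These functions lie in $\Xi$. By \ref{fm} and \ref{relations} the series (\ref{special}) converge and transform with weight $j+2$ under the Weil representation.

The substitution $\varphi_2\mapsto\varphi_2+N\varphi_1$ gives a theta decomposition $\phi=\sum h_\sigma(\tau)\vartheta_\sigma(\tau,z)$ of each component. The sum is finite, the $h_\sigma$ are formal series, and the $\vartheta_\sigma$ are the series
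\[
\sum_{\rho\equiv\rho_0\bmod2mN}\Big(X_1+\frac{\rho}{2m}X_2\Big)^{a-i}X_2^i\,e\Big(\frac{\rho^2\tau}{4mN}+\frac{\rho z}N\Big).
\]
For each $\tau_0$ these are linearly independent functions of $z$. They remain independent on the points $\beta/\ell$ if $\ell$ is big enough. By Cramer's rule and (\ref{special}) with $\alpha=0$, each $h_\sigma$ is the expansion of a meromorphic function without pole at $\tau_0$. As $\tau_0$ is arbitrary, $\phi$ converges.

The $\eta_{\mu_2}$ span a copy of the Weil representation of $M_2(\Z/N)$. Moreover $\SL_2(\Z)$ normalizes the operators $h_{\alpha,\beta}$ through its linear action on $(\alpha,\beta)$, as it does in the Jacobi group. So the transformation law of (\ref{special}) is the Jacobi law for $\phi$ at the points $z=(\alpha\tau+\beta)/\ell$. These points are dense as $\ell$ varies.
\end{proof}

\subsection{Hecke operators}
We view $(Q,\mu)$ as a lattice $\Lambda$ in a quadratic plane together with a map $\mu:\hat\Lambda\to M_2(\Z/N)$. If the plane is $M$ with a multiple of the norm form, then $\gamma\in\Gamma$ moves this datum to $(\gamma\Lambda,\mu\gamma^{-1})$.

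\begin{thm}\label{torsion}
If $b>0$, then $\Mh$ is torsion. If $b=0$, then $c^0_0(\gamma\Lambda,\mu\gamma^{-1})-c^0_0(\Lambda,\mu)$ is torsion for all $\Lambda\subset M$ and $\gamma\in\Gamma$.
\end{thm}
\begin{proof}
We show that these elements are killed by every linear map $\Mh\to\C$. Let $\ell\equiv1\bmod N$ be prime. The coefficient of $T(\ell)\Phi_\mu$ at $(\Lambda,Q)$ is the sum of the coefficients at $(\Lambda',\ell Q)$ for $\Lambda\subset\Lambda'\subset\ell^{-1}\Lambda$, restricted to $\Lambda$. The term $\Lambda'=\ell^{-1}\Lambda$ has weight $\ell$ and the others have weight $1$.

An embedding of $(\Lambda,\ell Q)$ in $\Hom(A,A')$ has totally isotropic image in $M_2(\F_\ell)$, of dimension $2$, $1$ or $0$. Accordingly it is counted $1$, $2$ or $2\ell+2$ times. This is also the number of ways to factor it through an $\ell$-isogeny on one side or the other. By \ref{classes} iii) we get
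\begin{equation}\label{eigen}
T(\ell)\Phi_\mu=\big(\ell^ka_\ell(f)+1+\ell^{b+1}\big)\Phi_\mu .
\end{equation}

The cusp form $\Phi_\mu$ generates a unitary representation of $\operatorname{GSp}_4(\Q_\ell)$ without one-dimensional constituents. The normalized spin Satake parameters of an infinite dimensional unitary spherical representation have absolute value at most $\ell^{1/2}$ \cite[Table A.2]{RS1}. So $\Phi_\mu\neq0$ forces $\ell^{(b+1)/2}-2\le4\ell^{1/2}$. For $b>0$ this fails for big $\ell$, and the first claim follows.

Let $b=0$. The count above is Yoshida's commutation relation for $T(\ell)$. There is a second such relation for the other generator of the Hecke algebra \cite[\S\S5--6]{Yo}. Both are identities between functions on $M_2(\Q_\ell)^2$, so they apply to $\Phi_\mu$ just as to theta series. They say that the spin Euler polynomial of $\Phi_\mu$ is
\[
(1-a_\ell(f)X+\ell X^2)(1-X)(1-\ell X).
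\]
Hence a non-zero $\Phi_\mu$ generates the representation of type IIb, which is induced from a character of the Siegel parabolic. Its twisted Jacquet module for a non-degenerate $Q$ is one-dimensional, and $\operatorname{SO}(Q)(\Q_\ell)$ acts trivially on it \cite{RS2}. Thus $c_0(\Lambda,\mu)$ is unchanged when $\Lambda\subset M$ is moved by an element of norm one in $M\otimes\Q_\ell$.

Choose a prime element $\varrho\in\of$ of degree one, close to $\gamma^{1/2}$ at $q$ and close to $1$ at the other divisors of $ND(Q)$. Then $\ell=\varrho\bar\varrho\equiv1\bmod N$. The global element $\varrho/\bar\varrho$ moves $(\Lambda,\mu)$ to an isomorphic datum. Its component at $\ell$ does not change $c_0$, and its other components act as $\gamma$. So $c_0$ is $\Gamma$-invariant. By induction on the discriminant, so is $c_0^0$.
\end{proof}

\section{Heegner classes and elliptic units}
We now specialize $\bz$ and $\be$ at points with CM by $M$. We show that the cup products of the resulting classes are negligible, while the classes themselves are not.

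\subsection{Definition and norm relations}
Let $x_0$ be the point of the modular tower given by a curve with CM by $\of$ and Tate module $\hat\of$. We identify $\operatorname{Gal}(M^{\rm ab}/M)$ with $\hat\of^\times/\pm1$ so that $\sigma(x_0g)=x_0\sigma g$. The image of $x_0g$ in $Y$ has residue field $M_g$, the fixed field of
\[
U_g=\{\sigma\in\hat\of^\times: g^{-1}\sigma g\in\GL_2(\hat\Z),\ g^{-1}\sigma g\equiv1\bmod N\}.
\]
For $\ell\nmid N$ choose $g_\ell\in\GL_2(\Q_\ell)$ with $g_\ell\of_\ell=\Z_\ell+\ell\of_\ell$, and put $G_\ell=\of_\ell^\times/(\Z_\ell+\ell\of_\ell)^\times$.

Let $s$ be a big integer and $g_0=d_s$. Let $\nu$ be a character of $\hat\of^\times$ which equals $\nu_0$ on $\Delta$ and has order $q^{2s}$ on $\Gamma$. We adjoin its values to $\Oh$. There is one {\em exceptional case}, namely $b=0$ with $p$ large and inert in $M$. In that case we take $g_0=d_sg_p$ and multiply $\nu$ by the quadratic character of $G_p$.

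Let $\iota,\bar\iota:\of_p\to\Oh$ be the two ring maps. Define Galois characters
\[
\theta=\nu\iota^a,\qquad\theta'=\nu^{-1}\iota^k\bar\iota^{\,a+k},\qquad\chi=\theta'\cdot\iota\bar\iota .
\]
Since $\iota\bar\iota$ is the cyclotomic character, $T\otimes\theta=W\otimes\chi^{-1}$. Let $g$ have $p$-component in $\of_p^\times$ (no condition if $b=0$), and assume $\nu(U_g)=1$. Then we have classes
\[
z_g=\langle\iota^a,(x_0g)^*\bz\rangle\in H^1(M_g,W\otimes\chi^{-1}),\qquad
u_g=\langle\iota^k\bar\iota^{\,a+k},(x_0g)^*\be\rangle\in H^1(M_g,\chi).
\]
Put $\Oh_S=\of[1/Np]$. Let $z\in H^1(\Oh_S,W\otimes\chi^{-1})$ and $u\in H^1(\Oh_S,\chi)$ be the corestrictions of $z_{g_0}$ and $u_{g_0}$.

Let $h$ be a squarefree product of primes $\ell\equiv1\bmod Np^n$. These primes split in $M$, say $\ell=\lf\bar\lf$. Let $\omega$ be a character of $\prod_{\ell|h}G_\ell$ with values in a finite free $\Oh_n$-algebra. Corestriction for $g=g_0\prod_{\ell|h}g_\ell$ gives
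\[
z_h(\omega)\in H^1(\Oh_S[1/h],W\otimes(\chi\omega)^{-1}),\qquad u_h(\omega)\in H^1(\Oh_S[1/h],\chi\omega).
\]

\begin{lemma}\label{norm}
Let $\ell\nmid h$ be a further such prime and $\gamma=\chi\omega(\Fr_\lf)$. Then
\[
z_{h\ell}(\omega)=(a_\ell(f)-\gamma-\gamma^{-1})z_h(\omega),\qquad u_{h\ell}(\omega)=(2-\gamma-\gamma^{-1})u_h(\omega).
\]
\end{lemma}
\begin{proof}
The sublattices of index $\ell$ in $\of_\ell$ are $\lf\of_\ell$, $\bar\lf\of_\ell$ and one free orbit of $G_\ell$. The first two give the conjugates of the point under $\Fr_\lf^{-1}$ and $\Fr_{\bar\lf}^{-1}$. Now apply \ref{classes} iii) and use $\ell\equiv1\bmod Np^n$.
\end{proof}

\begin{prop}\label{cup}
We have $z_h(\omega)\cup u_h(\omega)\approx0$, with a constant independent of $h$ and $\omega$.
\end{prop}
\begin{proof}
By the projection formula the cup product is the image of
\[
\sum_{\sigma\in\hat\of^\times/\pm U_g}(\nu^{-1}\omega)(\sigma)\,\Cor_{M_g/M}(z_g\cup u_{\sigma g}).
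\]
The curves at $x_0g$ and $x_0\sigma g$ have the same endomorphism ring. After changing the second level structure, and replacing $\be$ by a translate, they define a point of $Y_2(N)$. As $p\ne q$, the polynomial $\iota(v)^a\iota(v')^k\bar\iota(v')^{a+k}$ is an $\Oh$-linear combination of the $P_i$ for a basis of $\Hom(A,A')$. By \ref{primitive} each term is the corestriction to $M\subset\Q(\mu_N)$ of a combination of elements $c_i^0(Q,\mu)$.

If $b>0$, these lie in $\Mh_{\rm tors}$ by \ref{torsion}. If $b=0$, replacing $\sigma$ by $\gamma\sigma$ with $\gamma\in\Gamma$ moves the lattice $\Hom(A,A')$ by $\gamma$. As $\nu$ is non-trivial and $\omega$ is trivial on $\Gamma$, the sum is a combination of the differences in \ref{torsion}. These also lie in $\Mh_{\rm tors}$.

The image of $\Mh_{\rm tors}$ at $\lambda$ lies in the finite torsion subgroup of $H^2$. By \ref{fg} the group $\Mh_{\rm tors}[1/N_1]$ is finite, so this image is zero for large $p$.
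\end{proof}

\subsection{Non-vanishing}
We use a theorem of Ihara \cite{Ih}. Let $N'\ge3$ and let $v\equiv-1\bmod N'$ be prime. Then a component of $X(N')$ over $\F_{v^2}$ has no non-trivial connected \'etale cover in which all supersingular points split completely.

\begin{prop}\label{nonzero}
If $s$ is big enough, then $z$ and $u$ are non-zero. If $p$ is large, they are non-zero modulo $p$.
\end{prop}
\begin{proof}
We treat $z$; the proof for $u$ is the same. In this proof $\Oh$ is the ring before the values of $\nu$ are adjoined, and constants are independent of $s$.

Fix $n$. Choose a prime $v$ whose Frobenius is a complex conjugation on $T/p^n$ and on $\mu_{Np^{2n}}$. Then $v$ is inert in $M$, and the reduction $\bar x_0$ at a place over $v$ is supersingular. Let $\Gh$ be the group of $g\in\GL_2(\A^{(v)})$ with $p$-component in $\GL_2(\Z_p)$ (no condition if $b=0$).

The points $\bar x_0g$ are all the supersingular points of $Y$. They are rational over $\F_{v^2}$, and their Frobenius acts trivially on the coefficients modulo $p^n$. Evaluate $\bz$ on this Frobenius and trivialize $\Hh$ by the level structure. This gives a function
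\[
\mathbf F:\Gh\to\of_p^{[a]}\otimes T/p^n .
\]
It is left invariant under the prime-to-$v$ quasi-isogenies of $\bar x_0$ which lie in $\Gh$. Put $F=\langle\iota^a,\mathbf F\rangle$. Under right translation $F$ is an eigenfunction for $\Delta$ and satisfies \ref{classes} ii) and iii).

{\em Step 1: $F\approx0$ is impossible for big $n$, and for $n=1$ if $p$ is large.} Let $U\subset\SL_2(\Z_p)$ be the congruence subgroup of level $N$. The $U$-translates of $\iota^a$ span the polynomials of degree $a$ up to a constant. So $F\approx0$ gives $\delta\mathbf F=0$ for a constant $\delta$.

On $Y(Np^{2n})$ the class $\delta\bz$ modulo $p^n$ defines an abelian cover. It is unramified at the cusps by Abhyankar's lemma, and the supersingular points split in it. By Ihara's theorem it is trivial. Hence on each geometric component of $Y$ the class $\delta\bz$ comes from $H^1(U,\of_p^{[a]}\otimes T/p^n)$.

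This group is $\approx0$. Its exponent is bounded in $n$ because $H^1(\mathfrak{sl}_2,\cdot)=0$. It vanishes for large $p$, because $H^1(\SL_2(\F_p),\Sym^a\F_p^2)=0$ for $p>a+3$ and $\SL_2(\Z/p^2)\to\SL_2(\F_p)$ does not split. This contradicts \ref{classes} iv).

{\em Step 2: if $z\equiv0\bmod p^n$ for arbitrarily big $s$, then $F\approx0$.} First exclude the exceptional case. Restrict $z$ to $M_{g_0}$ and evaluate on Frobenius. The sum over $\Delta$ only contributes a constant, by \ref{classes} i). So
\[
\sum_{\gamma\in\Gamma/\Gamma^{q^{2s}}}\nu(\gamma)F(\gamma d_s)\approx0 .
\]
Let $q^{s_0}$ be the order of $\mu_{q^\infty}(\Oh)$. Representatives of $\mu_{q^{2s}}/\mu_{q^{s_0}}$ form a basis of $\Oh[\mu_{q^{2s}}]$ over $\Oh$. Hence the sum over each coset of $\Gamma^{q^{2s-s_0}}$ is $\approx0$. Now $d_s^{-1}\exp(jq^{2s-s_0}\sqrt{-q})d_s$ tends to $\bn(j/q^{s_0})$. So for big $s$ there is a primitive $q^{s_0}$-th root of unity $\zeta$ such that
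\[
F_\zeta(g):=\sum_{j\bmod q^{s_0}}\zeta^jF\big(g\,\bn(j/q^{s_0})\big)
\]
is $\approx0$ on $\Gamma d_s$.

By strong approximation, the double cosets of determinant one on which $F_\zeta$ is defined form a finite quotient of $\Gamma'\backslash\SL_2(\Q_q)$, where $\Gamma'$ is a cocompact lattice. Let $\mathcal B$ be a small open subgroup of the lower triangular group. Then $\Gamma\mathcal B$ is open and $d_s^{-1}\mathcal Bd_s$ stays small. By mixing (Howe--Moore), $\Gamma d_s$ meets every such double coset for big $s$. So $F_\zeta\approx0$ in determinant one.

The action of $\Delta$ extends this to all components whose determinant, normalized to be a unit, is a square at $q$. As $f$ has no CM by $M$, we can fix an inert prime $\ell\nmid N$ with $t_\ell\ne0$. The operator $T_\ell$ exchanges the two classes of components. So $F_\zeta\approx0$ everywhere. Translation by $\operatorname{diag}(\Z_q^\times,1)$ gives the same for all primitive $\zeta$. Their sum is $q^{s_0}F$ by \ref{classes} ii), and hence $F\approx0$.

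In the exceptional case we have $n=1$. The same argument shows that $\sum_{\sigma\in G_p}\nu(\sigma)F(g\sigma g_p)$ vanishes for all $g$. The group $G_p$ acts simply transitively on $\mathbb P^1(\F_p)$, and the Steinberg representation is irreducible modulo $p$. So $F(gg_p)$ is right invariant under $\GL_2(\Z_p)$, as is $F$. Then $F$ is invariant under $\SL_2(\Q_p)$, and by strong approximation under $\SL_2(\Q_q)$. Now \ref{classes} ii) gives $F=0$.
\end{proof}

An open subgroup of the wild inertia group at $q$ acts trivially on $W$ and on $\mu_{Np^\infty}$. For big $s$ the character $\chi$ is non-trivial on it. So for every $q$-th root of unity $\gamma_0\neq1$ there is an element $\sigma_q$ with
\begin{equation}\label{sigmaq}
\sigma_q=1\text{ on }W\text{ and on }\mu_{Np^\infty},\qquad\chi(\sigma_q)=\gamma_0,\qquad\chi(\bar\sigma_q)=\gamma_0^{-1}.
\end{equation}
Here the bar denotes conjugation by a fixed complex conjugation. In particular the groups containing $z$ and $u$ are torsion free.

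\begin{prop}\label{rankone}
If $s$ is big enough, then $H^1(\Oh_S,\chi/p^n)/\Oh u\approx0$.
\end{prop}
\begin{proof}
We claim that $\theta'$ is non-trivial on the decomposition group at each $w|Np$, and remains so modulo $p$ if $p$ is large. For $w|N$ it is ramified by the choice of $\nu$. For large inert $p$ its reduction is ramified, because $b>0$ or because of the quadratic character. For split $p$ the decomposition group has infinite image in $\Gamma$, so the claim holds for big $s$. By local duality $H^2(M_w,\chi)\approx0$.

Now insert (\ref{soule}) into the definition of $u$ and sort the torsion points into $\hat\of^\times$-orbits, as in \cite[5.1.2]{Ki1}. Only points whose order is divisible by the conductor of $\nu$ contribute. Thus $u$, multiplied by the Euler factor at $p$, is a multiple of the first class of the Euler system of elliptic units twisted by $\theta'$. For large $p$ the multiple is integral, and the Euler factor is a unit by the claim. By \ref{nonzero} that first class is not torsion, and it is not divisible by $p$ if $p$ is large.

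Rubin's theorems \cite[2.2.3, 2.2.2]{Ru} say that the strict Selmer group of the Cartier dual of $\chi$ is then finite, respectively zero. The error terms in the second theorem vanish by (\ref{sigmaq}). By Poitou--Tate duality $H^2(\Oh_S,\chi)\approx0$. The Euler characteristic formula now shows that $H^1(\Oh_S,\chi)$ has rank one, and the result follows.
\end{proof}

\section{Proof of the main theorem}
We fix $s$ and $\nu$ as in the last section. First we construct classes ramified at an auxiliary prime whose cup product with $z$ is negligible. Then we apply global duality.

\subsection{A derivative class}
Let $G$ be the Galois group of the maximal extension of $M$ unramified outside $Np$.

\begin{lemma}\label{image}
a) The image of $\Oh[G]$ in $\End W$ contains $\delta\End W$ for a constant $\delta$.\\
b) The closed commutator subgroup of $G$ contains an element $\tau$ whose trace $t$ on $W$ is such that $t-2$ is a constant.\\
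c) Some element of $G$ acts on $W^*(1)$ by a scalar $\alpha$ such that $\alpha-1$ is a constant.
\end{lemma}
\begin{proof}
Over $\Q$ the representation is absolutely irreducible, and residually so for large $p$ \cite{Ri1,Ri2}. The same holds over $M$, because $a_\ell(f)\neq0$ for some inert $\ell$. This gives a).

If b) failed, the commutator subgroup would act unipotently, over the fraction field or the residue field respectively. By irreducibility it would act trivially, which is impossible.

For c), note that $\det W^*(1)$ has infinite order. So the reductive Lie algebra of the image has non-zero centre. Without CM the centre consists of scalars \cite{Ri1}. With CM the image of $\Z_p^\times$ under reciprocity contains the required scalar.

For large $p$, suppose that the residual image contains no scalar $\ne1$. Then it embeds in $\operatorname{PGL}_2$, and its abelianization has order at most $4$ by Dickson's classification. But the determinant has larger order. So there is a residual scalar $\neq1$, and a lift of order prime to $p$ is again scalar.
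\end{proof}

Choose $\gamma_0$ in (\ref{sigmaq}) such that $t-\gamma_0-\gamma_0^{-1}$ is a unit; this is possible as $q\ge7$. Write $W_n$ and $\chi_n$ for the reductions modulo $p^n$. Let $H\subset G$ be the subgroup acting trivially on $W_n$, on $\chi_n$ and its conjugate, and on $\mu_{Np^n}$. Fix a generator of $\mu_{p^n}$. For $w\nmid Np$ let $\sigma_w$ be a corresponding generator of tame inertia.

\begin{prop}\label{derivative}
Let $g\in\tau H$ and fix a finite quotient of $G$. There are primes $\ell_0,\ell\equiv1\bmod Np^n$ such that $\Fr_{\lf_0}=\tau\sigma_q$ and $\Fr_\lf=g$ in this quotient, and a class $\kappa\in H^1(\Oh_S[1/\ell_0\ell],\chi_n)$, with
\[
\kappa\cup z\approx0,\qquad\kappa(\sigma_\lf)=\delta u(g),\qquad\kappa(\sigma_{\bar\lf})=-\delta u(\bar g).
\]
Here $\delta$ is a constant, and all constants are independent of $g$.
\end{prop}
\begin{proof}
Enlarge the quotient so that it is stable under conjugation and so that $G/H$, $\mu_{p^{n+1}}$ and $u$ modulo $p^n$ factor through it. Choose $\ell_0$ by Chebotarev's theorem. By \ref{norm}, $u_{\ell_0}(1)$ and $z_{\ell_0}(1)$ are unit multiples of $u$ and $z$. Let $\omega_0$ be the character of $G_{\ell_0}$ with values in $\Oh_n[X]/X^3$ which sends a generator to $1+X$.

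The field of $\omega_0$ is totally ramified at $\ell_0$. So we can choose $\ell$ with $\Fr_\lf=g$ and $\omega_0(\Fr_\lf)=1+X$. Let $\log:G_\ell\to\Z/p^n$ satisfy $\log\sigma_\lf=1$. Then also $\log\sigma_{\bar\lf}=1$, as conjugation inverts both $G_\ell$ and $\mu_{p^n}$. Put
\[
\omega=\omega_0\cdot(1+\varepsilon\log),\qquad\text{with values in }\Oh_n[X,\varepsilon]/(X^3,\varepsilon^2).
\]

By \ref{norm}, the class $u_{\ell_0\ell}(\omega)$ is congruent to $-X^2u_{\ell_0}(\omega_0)$ modulo $\varepsilon$. So a unit multiple of it is represented by a cocycle $U$ with $U\equiv X^2u\bmod\varepsilon$. For $w|\ell$ the relation $\Fr_w\sigma_w\Fr_w^{-1}=\sigma_w^\ell$ gives
\[
(\chi\omega(\Fr_w)-1)\,U(\sigma_w)=(\omega(\sigma_w)-1)\,U(\Fr_w)=\varepsilon X^2u(\Fr_w).
\]
Modulo $\varepsilon$ we have $\chi\omega(\Fr_w)=(1+X)^{\pm1}$, with the sign $+$ at $\lf$ and $-$ at $\bar\lf$. As $U(\sigma_w)$ is divisible by $\varepsilon$, we get
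\begin{equation}\label{residue}
U(\sigma_w)\equiv\pm\varepsilon Xu(\Fr_w)\bmod X^2 .
\end{equation}

From now on we work modulo $X^2$. Then $U=\varepsilon y$ for a cocycle $y$ with values in $\chi\omega_0$. The class $y\bmod X$ is unramified at $\ell$ by (\ref{residue}). It is unramified at $\ell_0$ because $\gamma_0^{\pm1}-1$ is a unit. By \ref{rankone} there are a constant $\delta$, an element $\beta\in\Oh$ and a class $\kappa$ with
\[
\delta y=\beta\,u_{\ell_0}(\omega_0)+X\kappa .
\]
The values $\kappa(\sigma_w)$ are read off from (\ref{residue}). Finally, \ref{norm} gives
\[
\delta\,U\cup z_{\ell_0\ell}(\omega)=(t-2)\,\varepsilon\,\big(\beta\,u_{\ell_0}(\omega_0)\cup z_{\ell_0}(\omega_0)+X\,\kappa\cup z_{\ell_0}(1)\big).
\]
The left side and the first term on the right are $\approx0$ by \ref{cup}. The equation lives in $H^2(\Oh_S[1/\ell_0\ell],W_n)\otimes\Oh_n[X,\varepsilon]/(X^2,\varepsilon^2)$. Its coefficient of $X\varepsilon$ shows that $\kappa\cup z\approx0$.
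\end{proof}

\subsection{Proof of theorem \ref{newform}}
Write $(\cdot)^D=\Hom_\Oh(\cdot,\Oh_n(1))$. Let $c\in H^1(\Oh_S,W_n^D)$ be locally trivial at all $w|Np$. We show that $c\approx0$.

The class $z$ defines an extension
\[
0\to W_n\to\widetilde W\to\chi_n\to0
\]
whose boundary map is the cup product with $z$. By \ref{rankone} and \ref{cup}, the kernel of $H^2(\Oh_S,W_n)\to H^2(\Oh_S,\widetilde W)$ is $\approx0$. Dually, the cokernel of $H^1_c(\Oh_S,\widetilde W^D)\to H^1_c(\Oh_S,W_n^D)$ is $\approx0$. After multiplying $c$ by a constant, we can therefore lift it to a cocycle $\tilde c$ of $G$ with values in $\widetilde W^D$ which is locally trivial at all $w|Np$.

Let $x\in\widetilde W$ lift $1\in\chi_n$. Let $g$ lie in $\tau H$ or in $\bar\tau H$. Then $x_g=(g^2-tg+1)x$ is fixed by $g$. If $x'$ is any fixed vector with image $\beta\in\chi_n$, then $(2-t)x'=\beta x_g$. Put $J(g)=\langle\tilde c(g),x_g\rangle$.

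Take $g\in\tau H$ and apply \ref{derivative} with a quotient through which $\widetilde W$ and $\tilde c$ factor. As $\kappa\cup z\approx0$, a constant multiple of $\kappa$ lifts to a class $\tilde\kappa$ with values in $\widetilde W$. Global reciprocity for $\tilde c\cup\tilde\kappa$ gives
\[
\sum_{w|\ell_0\ell}\langle\tilde c(\Fr_w),\tilde\kappa(\sigma_w)\rangle=0 .
\]
The vector $\tilde\kappa(\sigma_w)$ is fixed by $\Fr_w$. For $w|\ell_0$ it is therefore killed by $t-2$. The two remaining terms give
\begin{equation}\label{recip}
u(g)J(g)-u(\bar g)J(\bar g)\approx0\qquad\text{for all }g\in\tau H .
\end{equation}

For $h_1,h_2\in H$ the commutator $[h_1,h_2]$ acts trivially on $\widetilde W$ and is killed by $u$. The cocycle relation shows that $\tilde c([h_1,h_2])$ lies in $\chi_n^D$ and equals, up to a universal sign,
\[
\Psi(h_1,h_2)=\langle c(h_1),z(h_2)\rangle-\langle c(h_2),z(h_1)\rangle .
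\]
So replacing $g$ by $[h_1,h_2]g$ changes $J(g)$ by $\pm(2-t)\Psi(h_1,h_2)$. Subtract the two instances of (\ref{recip}), and then compare $g=\tau h$ with $g=\tau$. We obtain
\[
u(h)\Psi(h_1,h_2)-u(\bar h)\Psi(\bar h_1,\bar h_2)\approx0\qquad\text{for all }h\in H .
\]
Conjugating $h$ by $\sigma_q$ multiplies the two terms by $\gamma_0$ and $\gamma_0^{-1}$. Hence $u(h)\Psi(h_1,h_2)\approx0$.

The element $\sigma_q$ is central in $G/H$. So $H^1(G/H,\cdot)$ vanishes for $\chi_n$ and for $W_n\otimes\chi^{-1}$, and restriction to $H$ does not change the annihilators of $u$ and $z$. By \ref{nonzero} the values of $u$ on $H$ generate $\chi_n$ up to a constant. Thus $\Psi\approx0$.

Conjugating $h_1$ by $\sigma_q$ fixes the first term of $\Psi$ and multiplies the second by $\gamma_0^{-1}$. So $\langle c(h_1),z(h_2)\rangle\approx0$. The span of $z(H)$ is stable under $G$. By \ref{nonzero} and \ref{image} a) it is all of $W_n$ up to a constant. Hence $c|_H\approx0$. Finally $H^1(G/H,W_n^D)\approx0$ by \ref{image} c), and so $c\approx0$.

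By Poitou--Tate duality and passage to the limit over $n$, the finitely generated module $\Sha(M,W)$ is killed by a constant. So it is finite, and it is zero for large $p$. The kernel of $\Sha(\Q,W)\to\Sha(M,W)$ is killed by $2$. This proves the theorem.\qed

\subsection{End of the proof}
\begin{proof}[Proof of theorem \ref{main}]
The character of $E$ is the composite of a Hecke character of $K$ with $\Norm_{F/K}$ \cite[7.44]{Shi}. After extension of coefficients, $T_p\otimes\Q_p$ is a sum of characters of Hodge--Tate type $(r-i,r-j)$, where $i+j=m$ and $i,j\le\inf(m,d)<r$.

If $i\neq j$, the induction of such a character to $\Q$ is a sum of representations $V_\lambda(f)(r-\min(i,j))$. Here $f$ is a CM newform of weight $|i-j|+1\le r-\min(i,j)$, so theorem \ref{newform} applies.

If $i=j$, the character is $\Q_p(r-i)$ with $r-i\ge2$. The groups $H^2(\Oh_F[1/p],\Z_p(r-i))$ are finite, and almost all are zero, by the finiteness of $K_{2(r-i)-2}(\Oh_F)$ and \cite{So0}.

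These decompositions are integral for almost all $p$. Shapiro's lemma now gives b).

The local groups $H^2(F_v,T_p)$ are the coinvariants of $T_p(-1)$. They are finite, because $X$ has potentially good reduction and $m-2r+2\ne0$. So $H^2_p$ is finite. The Euler characteristic formula gives the rank of $H^1_p$.
\end{proof}

\begin{proof}[Proof of corollary \ref{formula}]
Part a) follows from \ref{main} and \ref{kings}.

For almost all $p$ the module $H^1_p$ is free, $\Sha(K,T_p)=0$, and $T_p(-1)$ has no global coinvariants. Then Poitou--Tate duality gives
\[
H^2_p\cong\bigoplus_{v\in S}T_pE(k)_{G_{K_v}} .
\]
Again for almost all $p$, the action of inertia kills the terms with $v|\ff$, and also those with $v|p$ if $k\ge1$. If $k=0$, the term at $v|p$ is $\Oh_p/(1-\bar\psi(v))$. In all cases the Fitting ideal of $H^2_p$ is generated by $\Eh_p$. So \ref{kings} gives b).

By b), the lattice in c) agrees with $\Oh_K\xi_0$ at almost all $p$, and so it is free of rank one. By \ref{kings}, the $p$-part of the generalized index of $\Oh_K\xi_0$ in it is the factor at $p$ in the formula. Finally, the covolume of $r_{\Dh}(\Oh_K\xi_0)$ is $|L^*(\bar\psi,-k)|^2=L^*(E/K,-k)$.
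\end{proof}

\end{document}
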